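\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\mathbb R^n}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\G}{\Gamma}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Dense point spectrum and positive Ricci curvature]{Dense point spectrum on manifolds with positive Ricci curvature and Euclidean volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Rellich type estimates. Embedded eigenvalues. Ricci curvature}
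\subjclass{58J50, 35J05, 53C21}

\begin{abstract}
We show that, in every dimension $n\ge3$, Rellich's theorem fails on manifolds with positive Ricci curvature and Euclidean volume growth. The eigenvalues of the Laplacian can be dense in $[0,\infty)$, even when the curvature decays quadratically up to a power of $\log\log r$.
\end{abstract}

\maketitle

\section{Introduction}

A basic question in spectral geometry is whether the Laplacian of a noncompact manifold can have eigenvalues inside its essential spectrum. For $\Rn$ the answer goes back to Rellich \cite{Rel}. If $u\not\equiv0$ solves the Helmholtz equation
\begin{equation}\label{helm}
\Delta u=-\la u,\qquad\la>0,
\end{equation}
outside a ball, then for some $c>0$ and all large $R$,
\begin{equation}\label{rel}
\int_{R<|x|<2R}u^2\ \ge\ cR.
\end{equation}
Banerjee and Garofalo deduced from \eqref{rel} that $u\notin L^p$ for $0<p\le\frac{2n}{n-1}$, see \cite{BG1}. In \cite{BG2} they proved the analogous estimate and Liouville theorem for the Baouendi-Grushin operator, sharpening a result of Garofalo and Shen \cite{GS}, and in \cite{BG3} they treated asymptotically flat operators in divergence form. The last three works rest on Rellich identities for a vector field which generates dilations, exactly or approximately.

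It is natural to ask which curvature conditions force such a theorem. The problem of excluding eigenvalues under nonnegative curvature was raised by Yau \cite{Y}. Positive results under pointwise conditions on the ends can be found in \cite{EF}, \cite{DG}, \cite{Ku} and \cite{IS}. The class in which dilations appear without further assumptions is that of complete manifolds with
\begin{equation}\label{class}
\Ric\ge0,\qquad\operatorname{Vol}B(o,r)\ge cr^n.
\end{equation}
Their tangent cones at infinity are metric cones \cite{CC}, and their Green function produces a vector field which is a dilation in an averaged sense \cite{CM}. Donnelly used this field to show that under \eqref{class} the essential spectrum is $[0,\infty)$, and that there are no eigenvalues if, in addition,
\begin{equation}\label{quad}
|\Rm|\le Cr^{-2},
\end{equation}
see \cite{D1}, \cite{D2}. To our knowledge, the literature does not decide whether \eqref{quad} can be removed.

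The purpose of this paper is to show that it cannot be removed, and that it can hardly be relaxed. We denote the Euclidean metric by $g_0$.

\begin{theorem}\label{main}
Let $n\ge3$ and $0<\ve<1$. There exists a smooth complete metric $g$ on $\Rn$ with the following properties.
\begin{itemize}
\item[(i)] $\Ric_g>0$ and $(1-\ve)g_0\le g\le(1+\ve)g_0$.
\item[(ii)] For large $|x|$,
\[
|\Rm_g(x)|\le C\,\frac{(\log\log|x|)^{13}}{|x|^2}.
\]
\item[(iii)] For every $\la$ in a dense subset of $(0,\infty)$, the equation $\Delta_gu=-\la u$ has a solution $u\not\equiv0$ in $\Rn$ such that $u(x)=O(|x|^{-N})$ for every $N$.
\end{itemize}
\end{theorem}

As a consequence, none of the conclusions of Rellich type survives in the class \eqref{class}.

\begin{theorem}\label{main2}
For every $n\ge3$ there exist complete $n$-manifolds with $\Ric>0$, and with asymptotic volume ratio arbitrarily close to one, on which the eigenvalues of $-\Delta$ are dense in $[0,\infty)$. A dense set of them have eigenfunctions which belong to $L^p$ for all $p>0$, and which violate \eqref{rel} even if its right-hand side is replaced by any power of $R$.
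\end{theorem}

Dense embedded point spectrum was constructed for Schr\"odinger operators by Naboko \cite{Na} and Simon \cite{Si}, and for manifolds by Jitomirskaya and Liu \cite{JL}. These examples are of Wigner-von Neumann type. The asymptotically flat ones in \cite{JL} are rotationally symmetric, and their radial curvature oscillates in sign and decays at about the rate $r^{-1}$. Both (i) and (ii) call for a different mechanism.

In each of a sparse sequence of annuli we turn a closed curve into a stable geodesic, keeping $\Ric>0$. This geodesic carries an approximate solution of \eqref{helm}. Where an approximate solution is nondegenerate, a much smaller error can be removed by a very small change of the metric. We may therefore add much weaker waves along geodesic segments which begin and end on the curve, then still weaker waves along segments which begin and end on the previous ones, and so on. After $2n+2$ steps the waves fill a spherical shell. Such a shell acts as a barrier, in which any sufficiently small solution can be cut off. The annuli are shared among countably many frequencies, and a fixed point argument completes the construction.

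Several ingredients have well-known antecedents. Quasimodes on stable closed geodesics are classical, see \cite{Ra}. Cutting off a wave where another one dominates is the principle behind the counterexamples of Pli\'s \cite{Pl} and Meshkov \cite{Me}. Deformations along curves which respect a lower bound for the scalar curvature appear in \cite{LNN}. The frequencies are treated in turn also in \cite{JL}. Lemma \ref{L:gap} is in the spirit of \cite{LSW}, and Lemma \ref{L:inner} is a variant of estimates of Burq \cite{Bu} and Cardoso and Vodev \cite{CV}.

\begin{remark}
The proof places an eigenvalue in each of countably many given intervals, but it does not prescribe the eigenvalues exactly. The exponent $13$ is not optimal, and we do not know whether the numerator in \emph{(ii)} can be replaced by an arbitrary function tending to infinity. The hypothesis $n\ge3$ enters through the geometry of Section \ref{S:pre}.
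\end{remark}

The paper is organised as follows. Section \ref{S:pre} contains the geometric constructions. In Section \ref{S:bar} we build the barriers, the outcome being Proposition \ref{P:bar}. In Section \ref{S:main} we prove Theorems \ref{main} and \ref{main2}.

\section{Preliminaries}\label{S:pre}

Unless otherwise stated, balls, distances, the derivative $\p$ and the norms $C^k$ are Euclidean, whereas $\nabla$, $\dv$ and $\Delta$ refer to the metric under consideration. The shell that we want to fill is
\[
\Sigma=\{1\le|x|\le4\}.
\]

We first choose a curve. Let $p_0,\dots,p_n$ be the vertices of a regular simplex centred at $0$ whose interior contains $\overline{B_5}$. Let $\mathcal T_i$ be a small $n$-simplex with barycentre $p_i$. We arrange that the vertices $q$ of all the $\mathcal T_i$ lie on distinct rays from the origin. Since $n\ge3$, there is a smooth embedded closed curve $\G\subset\{|x|>2\}$ such that:
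\begin{itemize}
\item $\G$ meets each segment $[q/2,2q]$ exactly at its two endpoints, and orthogonally;
\item $\G$ misses the simplices $\mathcal T_i$;
\item $\G$ has an arc in $\{2<|x|<3\}$.
\end{itemize}
Fix $s_1\in(0,\frac14)$ such that $\G$ has an embedded tubular neighbourhood of radius $2s_1$. Let $O_0$ be a union of $n+1$ open balls, centred at the $p_i$, with closures in the interiors of the $\mathcal T_i$.

\begin{lemma}\label{L:eucl}
There exist $\ve_1>0$ and compact sets $\mathcal K_0,\dots,\mathcal K_n$, with
\[
\mathcal K_0\subset O_0,\qquad\mathcal K_n=\{\tfrac12\le|x|\le5,\ \dist(x,\G)\ge s_1/2\},
\]
and with the following property. Each point of $\mathcal K_{k+1}$ lies on a segment which has distance at least $\ve_1$ from $\G\cup\{0\}$, and whose endpoints are centres of $\ve_1$-balls contained in $\mathcal K_k$.
\end{lemma}

\begin{proof}
Put $Y=\G\cup\{0\}$, and let $O_{k+1}$ be the union of the segments with endpoints in $O_k$. These sets are open, and $\mathcal K_n\subset O_n\setminus Y$. Suppose that a compact set $\mathcal K_{k+1}\subset O_{k+1}\setminus Y$ has been chosen, and let $x\in\mathcal K_{k+1}$. Since $n\ge3$, almost every line through $x$ misses $Y$. Hence $x$ lies on a segment which misses $Y$ and has endpoints in $O_k$. Small translates of this segment serve for the points near $x$. A finite covering of $\mathcal K_{k+1}$ now produces $\mathcal K_k\subset O_k\setminus Y$, and we conclude by descending induction.
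\end{proof}

Fix $a$ so large that $\{4/a\le|x|\le a/4\}$ contains $\G$, the $\mathcal T_i$, the segments $[q/2,2q]$, the segments of Lemma \ref{L:eucl}, and $\{\frac12\le|x|\le5\}$. We set
\[
A=\{1/a<|x|<a\},\qquad R_j=\exp(T^j),
\]
where $T=T(n)\ge2$ will be specified in Lemma \ref{L:inner}. Let $\Theta$ be smooth and nondecreasing, equal to $0$ near $0$ and to $1$ near $\infty$, with $\Theta'>0$ on $[1/a,a]$. For a small $\delta>0$, and with $\rho=|x|$, our background metric is
\[
b=d\rho^2+f(\rho)^2g_{\mathbb S^{n-1}},\qquad f(0)=0,\qquad f'(\rho)=1-\delta\Big(\frac{\rho^2}{1+\rho^2}+\sum_{j\ge1}j^{-2}\Theta(\rho/R_j)\Big).
\]
It is smooth on $\Rn$, and its sectional curvatures $-f''/f$ and $(1-f'^2)/f^2$ are positive. Moreover,
\begin{equation}\label{symb}
|\p^k(b-g_0)|\le C_k\delta(1+|x|)^{-k}.
\end{equation}
Here and in the rest of this section, the constants do not depend on $j$ or $\delta$. If $b_j$ is the pull-back of $R_j^{-2}b$ under $x\mapsto R_jx$, then in $A$
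\begin{equation}\label{bj}
\|b_j-g_0\|_{C^k}\le C_k\delta,\qquad\Ric_{b_j}\ge c\delta j^{-2}b_j.
\end{equation}

Next, we deform $b_j$ near $\G$. Choose a $b_j$-orthonormal frame of the normal bundle of $\G$, with derivatives bounded uniformly in $j$. Let $(\theta,y)\in(\R/\ell_j\mathbb Z)\times\R^{n-1}$ be the corresponding Fermi coordinates, where $\theta$ is arclength on $\G$ and $s=|y|\le s_1$. Let $\beta(\theta)\ge0$ be a bump function with integral one, supported in a fixed closed arc contained in $\{2<|x|<3\}$. Let $\chi$ be a cut-off function equal to $1$ on $[0,5]$ and to $0$ on $[6,\infty)$. With
\[
w=j^{-12},\qquad m=(s^2+w^2)^{1/2},\qquad\phi(s)=-j^{-3}\chi(j^{1/2}s)\,m^{2/3},
\]
and with a parameter $\tau\in[0,w]$, we define
\[
\tilde b=b_j+\chi(s/w)\big[(1+\tau\beta(\theta))^2d\theta^2+dy^2-b_j\big],\qquad g_{j,\tau}=e^{2\phi}\,\tilde b.
\]
The parameter $\tau$ will be used to adjust the length of $\G$ to a given frequency. We call a family of functions or tensors \emph{tame} if, for each $k$, its $C^k$ norm is at most $j^{C_k}$.

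\begin{lemma}\label{L:guide}
For all large $j$ and all $\tau\in[0,w]$, the metric $g=g_{j,\tau}$ has the following properties.
\begin{itemize}
\item[(a)] It is tame, it equals $b_j$ outside $\{s<6j^{-1/2}\}$, and it depends on $\tau$ only in $\{2<|x|<3\}$. Furthermore, $|g-b_j|\le Cj^{-3}$ and $|\p g|\le Cj$.
\item[(b)] $\Ric_g\ge c\delta j^{-2}g$ and $|\Rm_g|\le Cj^{13}$ in $A$.
\item[(c)] In $\{s\le s_1\}$ the $b_j$-geodesics normal to $\G$ are reparametrised $g$-geodesics, and $|\Rm_g|\le C\delta+Cj^{-3}s^{-4/3}$.
\end{itemize}
\end{lemma}

\begin{proof}
We work in Fermi coordinates and put $b^0=d\theta^2+dy^2$. Since $b_j=b^0$ on $\G$, we have
\[
|\tilde b-b^0|\le Cm,\qquad|\p\tilde b|\le C,\qquad|\p^2\tilde b|\le Cj^{12},\qquad|\p^k\phi|\le C_kj^{-3}m^{2/3-k},
\]
and $\tilde b=b_j$ for $s\ge6w$. This gives (a) and the upper bounds for the curvature. By the Gauss lemma $b_j(\p_s,\cdot)=ds$, and therefore $\tilde b(\p_s,\cdot)=ds$. The function $\int_0^se^\phi$ thus has a unit $g$-gradient parallel to $\p_s$, which proves (c).

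For the Ricci curvature we use the formula
\[
\Ric_g=\Ric_{\tilde b}-(n-2)(\nabla^2\phi-d\phi\otimes d\phi)-\big(\Delta\phi+(n-2)|d\phi|^2\big)\tilde b,
\]
whose right-hand side is computed with $\tilde b$. The $b^0$-Hessian of $m^{2/3}$ has the eigenvalue $0$, the eigenvalue $\frac23m^{-4/3}$ with multiplicity $n-2$, and a radial eigenvalue which is at least $-\frac29m^{-4/3}$. Hence, in the flat metric,
\[
(n-2)\nabla^2m^{2/3}+(\Delta m^{2/3})\,b^0\ \ge\ \frac{4(n-2)-2}9\,m^{-4/3}b^0\ \ge\ \frac29\,m^{-4/3}b^0.
\]
The change from $b^0$ to $\tilde b$, and the terms quadratic in $d\phi$, contribute $O(j^{-3}m^{-1/3})$. For $s\le5j^{-1/2}$ we therefore obtain
\[
\Ric_g\ge\Ric_{\tilde b}+\tfrac19j^{-3}m^{-4/3}\,\tilde b.
\]
When $s\le6w$ the last term is of order $j^{13}$, and it dominates $\Ric_{\tilde b}=O(j^{12})$. When $6w\le s\le5j^{-1/2}$ we use \eqref{bj}. Finally, in the region $s\ge5j^{-1/2}$ the $C^2$ norm of $\phi$ is $O(j^{-7/3})$, and \eqref{bj} applies again.
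\end{proof}

A unit speed $g_{j,\tau}$-geodesic $\gamma:[0,L]\to\{2/a\le|x|\le a/2\}$ will be called \emph{admissible} if
\begin{equation}\label{adm}
|\gamma(t)-\gamma(t')|\ge\tfrac12|t-t'|\ \text{ for all }t,t',\qquad\int_0^L|\Rm|(\gamma(t))\min(t,L-t)\,dt\le\tfrac18.
\end{equation}
We put $E_0=\G$, and we let $E_{i+1}$ be the union of $E_i$ and of all admissible geodesics with both endpoints in $E_i$.

\begin{lemma}\label{L:fill}
If $\delta$ is small and $j$ is large, then $\Sigma\subset E_{2n+2}$ for every $\tau\in[0,w]$.
\end{lemma}

\begin{proof}
The radial segments $[q/2,2q]$ are $b_j$-geodesics normal to $\G$ at both ends. By Lemma \ref{L:guide} they are $g_{j,\tau}$-geodesics, and the integral in \eqref{adm} is $O(\delta+j^{-3})$. They are thus admissible, and the vertices $q$ belong to $E_1$.

By \eqref{bj}, the $b_j$-geodesics are $C\delta$-close in $C^1$ to straight segments. Those which keep a fixed distance from $\G$ are admissible. We now take successive geodesic cones from the vertices of $\mathcal T_i$. This produces a continuous map $\mathcal T_i\to E_{n+1}$ which is $C\delta$-close to the identity. By degree theory, $O_0\subset E_{n+1}$.

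Let $x\in\mathcal K_{k+1}$. We replace the segment of Lemma \ref{L:eucl} by the $b_j$-geodesic through $x$ with the same velocity and the same parameter interval. It is admissible, and its endpoints lie in $\mathcal K_k$. By induction, $\mathcal K_n\subset E_{2n+1}$.

A point of $\Sigma\setminus\mathcal K_n$ lies on a normal geodesic running from $\G$ to $\{s=s_1\}$. This geodesic ends in $\mathcal K_n$, and it is admissible by Lemma \ref{L:guide}(c).
\end{proof}

From now on $\delta$ is fixed, small in terms of $n$ and $\ve$, and such that Lemma \ref{L:fill} holds.

\section{Construction of the barriers}\label{S:bar}

Throughout this section $j$ is large, $\mu\ge e^j$, $g=g_{j,\tau}$, and
\[
P=\Delta_g+\mu^2\quad\text{in }A.
\]
A family of functions is \emph{moderate} if for each $k$ its $C^k$ norm is at most $\mu^{C_k}$. It is \emph{negligible} if its $C^k$ norm is at most $C_{k,M}\mu^{-M}$ for all $k$ and $M$. All constants are independent of $j$ and $\mu$. Note that $j\le\log\mu$, so that powers of $j$ are dominated by any positive power of $\mu$.

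The following notion of nondegeneracy is central. We say that $W\in C_0^\infty(A)$ \emph{controls} a set $E\subset A$ \emph{at height} $\sigma$ if every connected component of $\{x\in A:|\p W(x)|<\sigma\}$ which meets $E$ is relatively compact in $A$, and has first Dirichlet eigenvalue at least $2\mu^2$.

We begin with the wave carried by $\G$.

\begin{lemma}\label{L:ring}
There is a Borel function $\mu\mapsto\tau_j(\mu)\in[0,w]$ such that the following holds for $\tau=\tau_j(\mu)$. There is a moderate $W_0\in C_0^\infty(A)$, with $\|W_0\|_{C^4}\le\frac12$ and $PW_0$ negligible, which controls $\{s<w\}$ at a height $\sigma_0=\mu^{-C}\le\mu^{-1}$.
\end{lemma}

\begin{proof}
For $s\le5w$ we have $g=e^{2\phi}(d\tilde\theta^2+dy^2)$, where $\tilde\theta$ has period $\ell_j+\tau$. The function $U=\cos(\xi\tilde\theta)\Phi(s)$ solves $PU=0$ if
\begin{equation}\label{ode}
(\omega\Phi')'+\omega Q\Phi=0,\qquad\omega=(se^\phi)^{n-2},\qquad Q=\mu^2e^{2\phi}-\xi^2.
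\end{equation}
Here $\omega$ increases and $Q$ decreases. We take the regular solution with $\Phi(0)=1$, and $\xi=\mu e^{\phi(s_*)}$ with $s_*\in[2w,3w]$. Then $Q$ changes sign at $s_*$, and $|Q|\ge c\mu^2j^{-11}\ge\mu$ wherever $|s-s_*|\ge w/2$.

We claim that $\Phi(5w)=0$ for some $s_*$. If not, the number of zeros of $\Phi$ in $(0,5w)$ would be independent of $s_*$. For $s_*=2w$ there is at most one zero beyond $2w$. By Sturm comparison, passing to $s_*=3w$ does not decrease the number of zeros in $(0,2w]$, and it creates at least two in $(2w,\frac52w)$. This proves the claim. We select the least such $s_*$, and then the least $\tau\ge0$ for which $\xi(\ell_j+\tau)\in2\pi\mathbb Z$. These choices are Borel in $\mu$. They make $U$ single valued, and $\tau\le2\pi/\xi\le w$.

By \eqref{ode}, on $[0,s_*)$ the function $\Phi'^2+Q\Phi^2$ is nonincreasing, while $\omega^2(\Phi'^2/Q+\Phi^2)$ is nondecreasing. The first fact gives $|\Phi'|\le\mu$ on $[0,s_*]$. Consequently $|\Phi|\le\mu$ there, and $\Phi\ge\frac12$ on $[0,\frac1{2\mu}]$. The second fact then gives
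\begin{equation}\label{low}
\Phi^2+\Phi'^2\ge c\mu^{4-2n}\quad\text{on }[0,\tfrac32w].
\end{equation}
The maximum principle yields $|\Phi|\le\mu$ on $[s_*,5w]$, and then
\[
|\Phi(s)|\le\mu\,e^{-\sqrt\mu\,(s-7w/2)}\quad\text{on }[\tfrac72w,5w].
\]
We obtain $W_0$ by cutting off $U$ in $\{4w<s<\frac92w\}$ and multiplying by a suitable negative power of $\mu$. By interior elliptic estimates, $W_0$ is moderate and $PW_0$ is negligible.

Between two consecutive zeros of $\Phi$ in $(w,\frac32w)$ there is a point $\bar s$ at which $\Phi'=\Phi$. By \eqref{low}, $|\p U|\ge c\mu^{2-n}$ on the hypersurface $\{s=\bar s\}$, and also on the discs $\{s\le\bar s,\ \xi\tilde\theta\in\frac\pi4+\frac\pi2\mathbb Z\}$. These discs cut $\{s<\bar s\}$ into slabs of thickness $\pi/2\xi$. The first Dirichlet eigenvalue of such a slab is at least $(4-o(1))\mu^2$, and the lemma follows.
\end{proof}

Henceforth $\tau=\tau_j(\mu)$. The next lemma is the usual construction of geometric optics, in which we keep track of the dependence on $j$.

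\begin{lemma}\label{L:beam}
Given $d=j^{-C}$, there is $d'=j^{-C'}\le d/8$ with the following property. For each admissible geodesic $\gamma$ there are $2n$ moderate real functions $U_\alpha\in C_0^\infty(A)$ such that, uniformly in $\gamma$:
\begin{itemize}
\item[(a)] $PU_\alpha$ differs by a negligible function from a moderate function $F_\alpha$, supported within distance $d$ of the endpoints of $\gamma$;
\item[(b)] at each point within distance $d'$ of $\gamma$, and at distance at least $d/2$ from its endpoints, some $n$ of the vectors $\p U_\alpha$ have a determinant of modulus at least one.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $L>d/4$, since otherwise (b) is empty. Put $\Psi(t,\zeta)=\exp_{\gamma(0)}(t\nu(\zeta))$, where $\zeta\mapsto\nu(\zeta)$ is a normal chart of the unit tangent sphere with $\nu(0)=\gamma'(0)$.

Consider any geodesic of length $L$ on which the integral in \eqref{adm} is at most $\frac14$, and let $\mathcal R$ be its Jacobi operator in a parallel frame. The Jacobi matrix with $J(t_0)=0$ and $J'(t_0)=I$ satisfies
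\[
J(t)=(t-t_0)I-\int_{t_0}^t(t-r)\mathcal R(r)J(r)\,dr.
\]
Since $(t-r)(r-t_0)\le(t-t_0)\min(r,L-r)$, we infer that
\begin{equation}\label{jac}
|J(t)-(t-t_0)I|\le\tfrac13(t-t_0),\qquad0\le t_0\le t\le L.
\end{equation}
The function $|\Rm|$ has Lipschitz constant at most $j^C$. A continuity argument based on \eqref{jac} thus shows that, if $|\zeta|$ is less than a sufficiently negative power of $j$, then $|\Psi(t,\zeta)-\gamma(t)|\le C|\zeta|$, and the integral along $\Psi(\cdot,\zeta)$ stays below $\frac14$.

Each $\zeta$-derivative of $\Psi$ solves an inhomogeneous Jacobi equation. Its right-hand side is a polynomial in the derivatives of $\Psi$ and $\p_t\Psi$ of lower order, and in derivatives of the Christoffel symbols. By Duhamel's formula, \eqref{jac} and induction, $\Psi$ is tame. For $t\ge d/32$, \eqref{jac} also gives $|(d\Psi)^{-1}|\le C/d$. We apply the inverse function theorem, together with the first condition in \eqref{adm}. For some $\kappa=j^{-C}\ll d$, the map $\Psi$ is a diffeomorphism of $(d/32,L)\times\{|\zeta|<\kappa\}$ onto its image, with tame inverse.

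In these coordinates $g=dt^2+h_t$. If $\Lambda=(\det h_t)^{1/4}$, then
\[
P(e^{i\mu t}\mathsf a)=e^{i\mu t}\big(2i\mu\Lambda^{-1}\p_t(\Lambda\mathsf a)+\Delta_g\mathsf a\big).
\]
Let $\chi_1(\zeta)$ be a tame cut-off supported in $\{|\zeta|<\kappa\}$ and equal to one for $|\zeta|\le\kappa/2$. For $\pi_0\in\{1,\zeta_1,\dots,\zeta_{n-1}\}$ define the tame functions
\[
\mathsf a_0=\Lambda^{-1}\chi_1\pi_0,\qquad\mathsf a_{k+1}=\frac i2\Lambda^{-1}\int_{L/2}^t\Lambda\,\Delta_g\mathsf a_k\,dt'.
\]
Let $\mathsf a$ be the sum $\sum\mu^{-k}\mathsf a_k$, truncated at an index which tends to infinity sufficiently slowly with $\mu$. Then $P(e^{i\mu t}\mathsf a)$ is negligible, and $\|\mathsf a-\mathsf a_0\|_{C^1}\le j^C/\mu$. We multiply $e^{i\mu t}\mathsf a$ by a tame function of $t$, supported in $(d/32,L)$ and equal to one on $[d/16,L-d/16]$. The real and imaginary parts are the functions $U_\alpha$, and (a) holds.

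If $d'$ is small enough, both cut-offs equal one near any point $(t_0,\zeta^0)$ as in (b). By taking linear combinations with bounded coefficients, we may replace $e^{i\mu t}$ by $e^{i\mu(t-t_0)}$, and $\zeta_k$ by $\zeta_k-\zeta_k^0$. Take the imaginary part for $\pi_0=1$, and the real parts for the other choices of $\pi_0$. At $(t_0,\zeta^0)$ their Jacobian matrix in the variables $(t,\zeta)$ is
\[
\begin{pmatrix}\mu\Lambda^{-1}+O(j^C)&O(j^C/\mu)\\O(j^C)&\Lambda^{-1}I+O(j^C/\mu)\end{pmatrix}.
\]
Its determinant is at least $\mu j^{-C}$, and (b) follows by multilinearity.
\end{proof}

On a controlled set, any error can be exchanged for the divergence of a vector field which is supported where $\p W$ is not too small.

\begin{lemma}\label{L:abs}
Let $W$ be moderate, and suppose that it controls $E$ at height $\sigma=\mu^{-C}$. For every $F\in C_0^\infty(A)$ supported in $E$ there are a function $V$ and a vector field $X$, smooth, compactly supported in $A$, and linear in $F$, such that
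\[
F=PV-\dv X,\qquad\supp X\subset\{|\p W|\ge\sigma/2\},\qquad\|V\|_{C^k}+\|X\|_{C^{k-1}}\le\mu^{C_k}\|F\|_{C^{k+1}}.
\]
Moreover, $V=0$ on each component of $\{|\p W|<\sigma\}$ which misses $E$.
\end{lemma}

\begin{proof}
Let $D$ be the union of the components of $\{|\p W|<\sigma\}$ which meet $E$. It is relatively compact in $A$, because $W$ vanishes near $\p A$, and its first Dirichlet eigenvalue is at least $2\mu^2$. Hence there is $V_0\in H_0^1(D)$ with $PV_0=F$ and $\|V_0\|_{L^2}\le\|F\|_{L^2}$.

Let $\psi$ be a smooth function of $|\p W|^2/\sigma^2$, equal to $1$ where $|\p W|\le\sigma/2$ and to $0$ where $|\p W|\ge3\sigma/4$. Since $|\p W|=\sigma$ on $\p D$, the support of $\psi$ has distance at least $\mu^{-C}$ from $\p D$. Thus $\psi V_0$ extends smoothly by zero, and $F'=F-P(\psi V_0)$ vanishes where $|\p W|<\sigma/2$. We take
\[
V=\psi V_0+\mu^{-2}F',\qquad X=\mu^{-2}\nabla F'.
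\]
The bounds follow from the interior Schauder estimates on balls of radius $\mu^{-C}$.
\end{proof}

We now propagate control from $\G$ to $\Sigma$. This is the main step of the construction.

\begin{lemma}\label{L:ind}
Let $N\in\mathbb N$, and let $j$ be large in terms of $N$. For $0\le i\le2n+2$ there exist moderate functions $W_i\in C_0^\infty(A)$, moderate vector fields $X_i$ with $X_0=0$, and decreasing numbers $d_i=j^{-C_i}$ and $\sigma_i=\mu^{-C_i'}$, such that:
\begin{itemize}
\item[(a)] $PW_i+\dv(X_0+\dots+X_i)$ is negligible;
\item[(b)] $W_i$ controls the $d_i$-neighbourhood of $E_i$ at height $\sigma_i$;
\item[(c)] for $i\ge1$, $\supp X_i\subset\{|\p W_{i-1}|\ge\sigma_{i-1}/2\}$ and $\|W_i-W_{i-1}\|_{C^4}+\|X_i\|_{C^3}\le\sigma_{i-1}^{N+5}$.
\end{itemize}
\end{lemma}

\begin{proof}
The case $i=0$ is Lemma \ref{L:ring}. Assume that the objects with index $i$ have been constructed. Let $E$ be the $d_i$-neighbourhood of $E_i$, and let $d'$ be given by Lemma \ref{L:beam} for $d=d_i$.

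Choose a maximal $d'/2$-separated subset of $E_{i+1}\setminus E_i$. Through each of its points choose an admissible geodesic with endpoints in $E_i$, and let $\{U_\alpha\}$ be the collection of all the associated functions. There are at most $j^C$ of them. Take $d_{i+1}=d'/j$. By Lemma \ref{L:beam}(b) we have the following property.
\begin{itemize}
\item[$(*)$] If $x\notin E$ is within distance $d_{i+1}$ of $E_{i+1}$, then at every point of $B(x,d_{i+1})$ some $n$ of the $\p U_\alpha$ have a determinant of modulus at least one.
\end{itemize}

Lemma \ref{L:abs}, applied to $W_i$, gives $F_\alpha=PV_\alpha-\dv Y_\alpha$. Let the $c_\alpha$ be independent and uniformly distributed in $[-1,1]$, and put
\[
W_{i+1}=W_i+\eta\sum c_\alpha(U_\alpha-V_\alpha),\qquad X_{i+1}=\eta\sum c_\alpha Y_\alpha,\qquad\sigma_{i+1}=\eta^{n+1}.
\]
If $\eta\le\sigma_i^3$ is a sufficiently negative power of $\mu$, then (a) and (c) hold for all values of the $c_\alpha$. In particular, $\|W_{i+1}\|_{C^4}\le1$.

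Consider the grid of cubes of side $\sigma_i^2$. Let $\mathcal F$ be the set of points of their faces at which some $n$ of the vectors $\p(U_\alpha-V_\alpha)$ have a determinant of modulus at least one. At such a point we condition on the remaining coefficients, and find that $|\p W_{i+1}|\le2\sigma_{i+1}$ with probability at most $C(\sigma_{i+1}/\eta)^n$. A maximal $\sigma_{i+1}$-separated subset of $\mathcal F$ has at most $C\sigma_i^{-2}\sigma_{i+1}^{1-n}$ points. The product of these two bounds is $C\sigma_i^{-2}\eta<1$. We can thus fix the $c_\alpha$ so that
\begin{equation}\label{faces}
|\p W_{i+1}|\ge\sigma_{i+1}\quad\text{on }\mathcal F.
\end{equation}

To prove (b), let $x$ be within distance $d_{i+1}$ of $E_{i+1}$, and suppose that it belongs to a component $D'$ of $\{|\p W_{i+1}|<\sigma_{i+1}\}$. By (c), $|\p W_i|\le\sigma_i/2$ on $D'$. Hence there is a component $D$ of $\{|\p W_i|<\sigma_i\}$ which contains both $D'$ and a closed grid cube $\mathcal Q\ni x$.

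If $D$ meets $E$, the desired properties of $D'$ follow from those of $D$. Otherwise $x\notin E$, and all the $V_\alpha$ vanish on $D$. Then $\p\mathcal Q\subset\mathcal F$ by $(*)$, and \eqref{faces} forces $D'\subset\mathcal Q$. Since the side of $\mathcal Q$ is at most $\mu^{-2}$, the first eigenvalue of $D'$ exceeds $2\mu^2$.
\end{proof}

It remains to convert the vector fields into a change of metric. If $S$ is a field of trace-free, $g$-symmetric endomorphisms, we let $g_S=g(e^{-S}\cdot,\cdot)$. This metric has the same volume form as $g$, and
\begin{equation}\label{gS}
\Delta_{g_S}u=\dv_g(e^S\nabla u).
\end{equation}

\begin{proposition}\label{P:bar}
For every $N\in\mathbb N$ there exist a number $K(N)$ and a negligible family $\mathcal E\in C_0^\infty(A)$ such that the following holds for all large $j$ and all $\mu\ge e^j$. Suppose that $v\in C^\infty(\overline A)$ satisfies
\[
Pv=\mathcal E\ \text{ in }A\setminus\Sigma,\qquad\|v\|_{C^7}\le\mu^{-K(N)}.
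\]
Then there exist a smooth function $u\not\equiv0$ and a smooth field $S$ as above, with $u-v$ and $S$ compactly supported in $A$, such that
\[
\Delta_{g_S}u=-\mu^2u\ \text{ in }A,\qquad|u|\le1,\qquad\|S\|_{C^3}\le\mu^{-N}.
\]
The map $v\mapsto S$ is continuous from $C^7$ to $C^3$.
\end{proposition}

\begin{proof}
Let $i_0=2n+2$, and define $\mathcal E=-PW_{i_0}-\dv(X_0+\dots+X_{i_0})$. By Lemmas \ref{L:fill} and \ref{L:ind}, $W_{i_0}$ controls $\Sigma$. Lemma \ref{L:abs} thus gives $Pv-\mathcal E=PV-\dv X_{i_0+1}$. With
\[
u=W_{i_0+1}=W_{i_0}+v-V,\qquad X=X_1+\dots+X_{i_0+1},
\]
we obtain the exact equation
\begin{equation}\label{exact}
Pu+\dv X=0.
\end{equation}
If $K(N)$ and $j$ are large, property (c) of Lemma \ref{L:ind} holds also for $i=i_0+1$. It follows that $\|u\|_{C^4}\le1$, and that $|\p u|\ge\sigma_i/4$ wherever $|\p W_i|\ge\sigma_i/2$. The case $i=0$ shows that $u\not\equiv0$.

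For a $g$-unit vector $\nu$ and a small vector $Z$, consider the symmetric endomorphism
\[
H=I+Z\otimes\nu+\nu\otimes Z-\langle Z,\nu\rangle\,\nu\otimes\nu+t\,(I-\nu\otimes\nu).
\]
It satisfies $H\nu=\nu+Z$ for every $t$. By the implicit function theorem, the condition $\det H=1$ determines $t$ as a smooth function of $(\nu,Z)$ which vanishes for $Z=0$. Near $\supp X$ we let $S=\log H$, with $\nu=\nabla u/|\nabla u|_g$ and $Z=X/|\nabla u|_g$. Elsewhere we let $S=0$.

At a point of $\supp X$, let $i$ be the least index for which the point lies in $\supp X_{i+1}$. There $|\p u|\ge\sigma_i/4$, while $X$ and its derivatives up to order three are $O(\sigma_i^{N+5})$. Hence $S$ is well defined, and its derivatives up to order three are bounded by
\[
j^C\sigma_i^{-4}\sigma_i^{N+5}\le\mu^{-N}.
\]
Finally, $e^S\nabla u=\nabla u+X$, so that the equation follows from \eqref{gS} and \eqref{exact}. Continuity holds because $u$ and $X$ are affine functions of $v$.
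\end{proof}

\section{Proof of Theorem \ref{main}}\label{S:main}

In this section we assemble the barriers. Let $\mathcal I_1,\mathcal I_2,\dots$ enumerate the open intervals with positive rational endpoints, and fix a large $j_0$. To the $l$-th interval we assign the indices
\[
\mathcal J_l=\{j\ge j_0:\ j\equiv2^{l-1}\ (\mathrm{mod}\ 2^l)\}.
\]
These sets partition $\{j\ge j_0\}$. For $j\in\mathcal J_l$ we write $j^\pm=j\pm2^l$, and we put
\[
D_j=\{3R_j<|x|<2R_{j^+}\}.
\]

A sequence $\la_l\in\mathcal I_l$ determines a smooth metric $\bar g$ on $\Rn$ as follows. For $j\in\mathcal J_l$ let $\mu_j=\sqrt{\la_l}\,R_j$. Let $\tau_j=\tau_j(\mu_j)$ if $\mu_j\ge e^j$, and $\tau_j=0$ otherwise. In each of the disjoint annuli $R_jA$, $j\ge j_0$, the metric $\bar g$ is the dilate of $R_j^2g_{j,\tau_j}$. Elsewhere $\bar g=b$.

\begin{lemma}\label{L:gap}
The numbers $\la_l\in\mathcal I_l$ can be chosen so that, for each $l$ and all large $j\in\mathcal J_l$, the distance from $\la_l$ to the Dirichlet spectrum of $-\Delta_{\bar g}$ in $D_j$ is at least $R_{j^+}^{-n-1}$.
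\end{lemma}

\begin{proof}
Take the $\la_l$ independent and uniformly distributed. By Lemma \ref{L:guide}(a), for $j\in\mathcal J_l$ the metric in $D_j$ depends only on the $\la_k$ with $k\ne l$. Since $\bar g$ is uniformly comparable to $g_0$, at most $C_lR_{j^+}^n$ Dirichlet eigenvalues lie below $1+\sup\mathcal I_l$. By Fubini's theorem, the assertion fails for the index $j$ with probability at most $C_l/R_{j^+}$. We conclude by the Borel-Cantelli lemma.
\end{proof}

We fix such a sequence $\la_l$. In Proposition \ref{P:bar} we may assume that $K(N)\ge N$ is increasing, and we put $M(N)=NK(N+1)$. We choose a nondecreasing sequence of positive integers $N_j\to\infty$ with $N_{2j}\le N_j+1$. We let it grow so slowly that, for all large $j$ and all $\mu\ge e^j$, the proposition holds with $N=N_j$, and
\begin{equation}\label{Esmall}
\|\mathcal E\|_{C^7}\le\mu^{-M(N_j)}.
\end{equation}

Let $\mathcal S$ be the set of sequences $S=(S_j)_{j\ge j_0}$, where $S_j$ is trace-free, symmetric for $g_{j,\tau_j}$, supported in $\overline A$, and such that
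\[
\|S_j\|_{C^{2,1}(\Rn)}\le R_j^{-N_j/2}.
\]
This set is convex, and it is compact in the product of the $C^2$ topologies. By placing $S_j(x/R_j)$ in the annulus $R_jA$, each $S\in\mathcal S$ defines a $C^2$ metric $\bar g_S$ on $\Rn$. In the rescaled annulus, $S_j$ changes the curvature by at most $j^CR_j^{-1/2}$. Also, $j\le C\log\log|x|$ in $R_jA$. If $j_0$ is large, \eqref{symb} and Lemma \ref{L:guide} therefore imply that
\begin{equation}\label{allS}
\bar g_S\ \text{satisfies (i) and (ii) of Theorem \ref{main} for every }S\in\mathcal S.
\end{equation}

Lemma \ref{L:gap} will allow us to solve the equation between two barriers with the same frequency. Inside the first such barrier we need an estimate which is insensitive to resonances.

\begin{lemma}\label{L:inner}
Let $T=T(n)$ be large enough, and let $\la>0$. There is a constant $C$ such that the following holds for all large $j$ and all $S\in\mathcal S$ with $S_j=0$. If $R=R_j$, $z\in C_0^\infty(B_{2R})$ and $h=(\Delta_{\bar g_S}+\la)z$, then
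\begin{equation}\label{inner}
\|z\|_{L^2}\le e^{C\sqrt R}\|h\|_{L^2},\qquad\|z\|_{L^2(|x|>R/a)}\le R^C\|h\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
Put $r=aR_{j-1}$ and $\mathcal A_t=\{2t<|x|<4t\}$, and write $\|\cdot\|$ for the norm in $L^2(B_{2R})$. In $\{r<|x|<2R\}$ the metric is $b$. There we can split $z=z_{\le L}+z_{>L}$ according to the degree of the spherical harmonics, and this splitting commutes with the Laplacian. We establish four estimates.

\emph{Step 1.} For compactly supported $y$, the Rellich identity for the conformal field $f\p_\rho$ reads
\[
\int\big(2f\p_\rho y+(n-1)y\big)(\Delta_b+\la)y=-\int\big(n-1-(n-2)f'\big)|\nabla y|^2-\la\int(nf'-n+1)y^2.
\]
Since $f'$ is close to one, this gives $\|y\|\le CR\|(\Delta_b+\la)y\|$ when $\supp y\subset B_{2R}$. Using a radial cut-off, we obtain for $t\ge r$
\begin{equation}\label{e1}
\|z\|_{L^2(|x|>4t)}\le CR\big(\|h\|+\|z\|_{H^1(\mathcal A_t)}\big).
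\end{equation}
The same holds with $z_{>L}$ in place of $z$ on both sides.

\emph{Step 2.} Let $t\ge r$ and $L\ge C_1t$, with $C_1=C_1(\la)$ large. Put $y=z_{>L}$ and
\[
\psi(\rho)=\big(e^{-cL\dist(\rho,[2t,4t])/t}-e^{-cL}\big)_+,
\]
with $c$ small. Testing the equation with $\psi^2y$ gives
\[
\int|\nabla(\psi y)|^2-\la\int\psi^2y^2=\int\psi'^2y^2-\int\psi^2yh.
\]
The angular part of the first integral is at least $(L/5t)^2\int\psi^2y^2$, and $|\psi'|\le(cL/t)(\psi+e^{-cL})$. Hence, for a smaller $c>0$,
\begin{equation}\label{e2}
\|z_{>L}\|_{H^1(\mathcal A_t)}\le C\|h\|+Ce^{-cL}\|z\|.
\end{equation}

\emph{Step 3.} The coefficient $y(\rho)$ of a harmonic of degree $k\le L$ vanishes near $\rho=2R$, and it solves
\[
y''+(n-1)\frac{f'}fy'+Q_ky=\hat h,\qquad Q_k=\la-\frac{k(k+n-2)}{f^2},
\]
where $\hat h$ is the corresponding coefficient of $h$. The energy $\mathsf E=y'^2+\la y^2$ satisfies $|\mathsf E'|\le C(\rho^{-1}+L^2\rho^{-2})\mathsf E+2|\hat h|\sqrt{\mathsf E}$. If $k\le c_0R$, with $c_0$ small, and $\rho\ge R/a$, then $Q_k\ge\la/2$. In this case $\mathsf E=y'^2+Q_ky^2$ satisfies $|\mathsf E'|\le C\rho^{-1}\mathsf E+2|\hat h|\sqrt{\mathsf E}$. By Gronwall's lemma,
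\begin{equation}\label{e3}
\|z_{\le L}\|_{H^1(|x|>r)}\le R^Ce^{CL^2}\|h\|,\qquad\|z_{\le c_0R}\|_{L^2(|x|>R/a)}\le R^C\|h\|.
\end{equation}

\emph{Step 4.} We use the three-ball inequality, see \cite{GL} and \cite{ARRV}. Suppose that $\dv(\mathbf A\nabla U)=H$ in $B_4\subset\R^{n+1}$, with $\mathbf A$ symmetric, uniformly elliptic and Lipschitz. Then
\[
\|U\|_{L^2(B_3)}\le C\big(\|U\|_{L^2(B_1)}+\|H\|_{L^2(B_4)}\big)^\vartheta\big(\|U\|_{L^2(B_4)}+\|H\|_{L^2(B_4)}\big)^{1-\vartheta},
\]
where $C$ and $\vartheta\in(0,1)$ depend only on $n$ and on the ellipticity and Lipschitz constants. We rescale this inequality and apply it to $e^{\sqrt\la\,x_{n+1}}z(x)$. Put $\mathcal N=\|z\|_{L^2(B_{4r})}+\|h\|$. If $t\ge\frac1{100}$, $B(x,4t)\subset B_{4r}$, and $t|\p\bar g_S|\le1$ in $B(x,4t)$, we obtain, with $\vartheta=\vartheta(n)$,
\[
\|z\|_{L^2(B(x,2t))}+\|h\|\le e^{Cr}\big(\|z\|_{L^2(B(x,t))}+\|h\|\big)^\vartheta\mathcal N^{1-\vartheta}.
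\]
Outside the annuli $R_iA$ we have $|\p\bar g_S|\le(1+|x|)^{-1}$, while $|\p\bar g_S|\le Ci/R_i$ in $R_iA$. Each point of $\overline{B_{2r}}$ can therefore be reached from $\mathcal A_r$ by a radial chain of at most $C_2\log r+Cj^2\le2C_2\log r$ such balls, where $C_2$ is an absolute constant. We iterate along the chains and sum over $O(r^n)$ final balls. This gives
\[
\mathcal N\le e^{Cr}\big(\|z\|_{L^2(\mathcal A_r)}+\|h\|\big)^{\vartheta'}\mathcal N^{1-\vartheta'},\qquad\vartheta'=r^{-C_3},\quad C_3=C_3(n).
\]
We take $T=6(C_3+1)$. Since $r=aR^{1/T}$, we conclude that
\begin{equation}\label{e4}
\|z\|_{L^2(B_{4r})}\le e^{R^{1/5}}\big(\|z\|_{L^2(\mathcal A_r)}+\|h\|\big).
\end{equation}

We now combine \eqref{e1}--\eqref{e4}, with $t=r$ and $L=R^{1/4}$, and find
\[
\|z\|\le e^{C\sqrt R}\|h\|+CR\,e^{R^{1/5}-cR^{1/4}}\|z\|.
\]
This proves the first inequality in \eqref{inner}. For the second we take $L=c_0R$ and $t=c_1R$, where $c_1$ is so small that $L\ge C_1t$ and $4t\le R/a$. By the inequality just proved, the right-hand side of \eqref{e2} is at most $C\|h\|$. Then \eqref{e1} bounds $z_{>L}$ in $\{|x|>R/a\}$, and \eqref{e3} bounds $z_{\le L}$.
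\end{proof}

All the tools are now in place.

\begin{proof}[Proof of Theorem \ref{main}]
We construct a continuous map $\mathcal S\to\mathcal S$, $S\mapsto\widehat S$. Fix $l$, and let $j_l\in\mathcal J_l$ be large. Its size, and the constants below, depend on $l$ but not on $S$. We call an index $j\in\mathcal J_l$ \emph{active} if $j\ge j_l$. For active $j$ we have
\[
e^j\le R_j^{2/3}\le\mu_j\le R_j^2,
\]
and $R_{j^\pm}$ are fixed powers of $R_j$. Let $\mathcal E_j$ be given by Proposition \ref{P:bar} for $N=N_j$ and $\mu=\mu_j$, and put
\[
F(x)=\sum_{j\ \mathrm{active}}R_j^{-N_j-2}\,\mathcal E_j(x/R_j).
\]
Given $S\in\mathcal S$, let $S'$ be obtained from $S$ by setting to zero the entries with index in $\mathcal J_l$. Let $\mathcal P=\Delta_{\bar g_{S'}}+\la_l$. We solve $\mathcal Pv=F$ separately in $B_{2R_{j_l}}$ and in each $D_j$ with $j$ active.

In $D_j$ the metrics $\bar g_{S'}$ and $\bar g$ differ by $O(R_j^{-N_j/2})$, which is at most $R_{j^+}^{-n-2}$. By the min-max principle and Lemma \ref{L:gap}, the Dirichlet problem has a unique solution, whose $L^2$ norm is at most $2R_{j^+}^{n+1}\|F\|_{L^2(D_j)}$.

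In the ball, the first inequality in \eqref{inner} and elliptic estimates show that the form $\int\mathcal Pz\,\mathcal Py$ is coercive on $H_0^2$. Let $z\in H_0^2$ satisfy $\int\mathcal Pz\,\mathcal Py=\int Fy$ for all $y\in H_0^2$, and take $v=\mathcal Pz$. Then $\mathcal Pv=F$ and $\int v^2=\int Fz$. By the second inequality in \eqref{inner}, $\|v\|_{L^2}\le R_{j_l}^C\|F\|_{L^2}$, both norms being taken in the ball.

These solutions depend continuously on $S$. We cut them off smoothly in the layers $\{R_j<|x|<2R_j\}$ and $\{3R_j<|x|<4R_j\}$, and we add them. The resulting function $v$ on $\Rn$ satisfies $\mathcal Pv=F$ outside the active shells $R_j\Sigma$. For active $j$, the function $v_j(x)=R_j^{N_j}v(R_jx)$ thus solves
\[
(\Delta_{g_{j,\tau_j}}+\mu_j^2)v_j=\mathcal E_j\quad\text{in }A\setminus\Sigma.
\]

Near $R_j\overline A$ the coefficients of $\mathcal P$ are smooth and do not depend on $S$. By interior estimates and \eqref{Esmall}, $v_j$ is smooth, it depends continuously on $S$ in $C^7(\overline A)$, and
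\[
\|v_j\|_{C^7}\le R_j^{C+N_j-cM(N_{j^-})}.
\]
Since $N_j\le N_{j^-}+1$, we have $M(N_{j^-})\ge N_{j^-}K(N_j)$. As $N_{j^-}\to\infty$, the right-hand side is at most $\mu_j^{-K(N_j)}$, provided that $j_l$ is large. Proposition \ref{P:bar} then yields a function $u_j$ and a smooth field $\widehat S_j$, with
\[
\|\widehat S_j\|_{C^3}\le\mu_j^{-N_j}\le R_j^{-2N_j/3}.
\]
For $j\in\mathcal J_l$ with $j<j_l$ we put $\widehat S_j=0$.

Doing this for every $l$, we obtain a continuous map of $\mathcal S$ into itself. By the Schauder-Tychonoff theorem it has a fixed point $S$. Each $S_j=\widehat S_j$ is smooth and compactly supported in $A$. Hence $g=\bar g_S$ is a smooth metric, and by \eqref{allS} it satisfies (i) and (ii). In particular, it is complete.

Fix $l$ again. Define $u(x)=R_j^{-N_j}u_j(x/R_j)$ in the active annuli $R_jA$, and $u=v$ elsewhere. The two definitions agree near the boundaries of these annuli. Inside them, $\Delta_gu=-\la_lu$ by Proposition \ref{P:bar}. In a neighbourhood of their complement the same equation holds, because there $F=0$ and $g=\bar g_{S'}$. Thus $u\not\equiv0$ is a smooth solution in all of $\Rn$.

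In an active annulus, $|u|\le R_j^{-N_j}$. Between $R_jA$ and $R_{j^+}A$, the $L^2$ bound for $v$ and local boundedness give $|u|\le R_j^{C-cM(N_j)}$. In both regions $|x|\le R_j^C$. Since $N_j\to\infty$, we conclude that $u=O(|x|^{-N})$ for every $N$. The numbers $\la_l\in\mathcal I_l$ are dense in $(0,\infty)$, and this proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Take the metric of Theorem \ref{main}. By (i), its asymptotic volume ratio is at least $\big(\frac{1-\ve}{1+\ve}\big)^{n/2}$. The solutions in (iii) belong to every $L^p$, and the integral in \eqref{rel} is $O(R^{-N})$ for every $N$. On a complete manifold the Laplacian is essentially self-adjoint on $C_0^\infty$, so that every $L^2$ solution of \eqref{helm} lies in its domain. Each $\la_l$ is therefore an eigenvalue.
\end{proof}

\end{document}
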